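\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\lel}{\preceq}
\newcommand{\tO}{\widetilde O}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\bz}{{\bar z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\begin{document}

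\title{Infinitely many chiral magnetic solitons of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A planar ferromagnet with Zeeman and uniaxial anisotropy energy has no static solitons, but an arbitrarily weak chiral (Dzyaloshinskii--Moriya) interaction produces one, the skyrmion of degree one. We show that it produces infinitely many in every degree. For each sufficiently small chiral coupling and each $N\in\Z$, the number of geometrically distinct smooth solutions on $\R^2$ with Skyrmion number $N$ and energy at most $E$ grows at least exponentially in $E$. The solutions are chains of holomorphic and anti-holomorphic harmonic maps, in which the repulsion between skyrmions is balanced by their attraction to smaller antiskyrmions. The gluing estimates are uniform in the number of bubbles.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

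\subsection{Magnetizations and their energy}

The state of a two-dimensional ferromagnet is a map $m:\R^2\to\S^2\subset\R^3$. We consider maps with $m-\hat k\in H^1(\R^2)$, where $\hat k=(0,0,1)$. They fall into topological classes labelled by the {\it Skyrmion number}
\[
 N(m)=\frac1{4\pi}\int_{\R^2} m\cdot(\p_2m\times\p_1m)\,dx\in\Z .
\]
In the normalization of Gustafson and Wang \cite{GW}, the energy of a chiral magnet is
\begin{equation}\label{energy}
 \E(m)=\int_{\R^2}\Big[\frac12|\nabla m|^2+\be k\,(m_1\p_2m_3-m_2\p_1m_3)
 +\be^2\Big(U-\frac\al2U^2\Big)\Big]dx,\qquad U:=1-m_3 .
\end{equation}
Here $k>0$ is the strength of the {\it Dzyaloshinskii--Moriya} interaction, and $\al\le1$. The potential is a pure Zeeman energy for $\al=0$ and a pure easy-axis anisotropy for $\al=1$. The parameter $\be>0$ only sets the unit of length, and we take $\be=1$. Equilibria, that is, static solutions of the Landau--Lifshitz equation, satisfy
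\begin{equation}\label{EL}
 \E'(m):=P_m\big[-\Delta m+k\,\nabla\times m-(1-\al U)\hat k\big]=0,
\end{equation}
where $P_m$ is the orthogonal projection onto $T_m\S^2$.

\subsection{Known solutions}

If $k=0$, Derrick's scaling argument shows that every smooth finite-energy solution of \eqref{EL} is constant. Bogdanov and Yablonskii \cite{BY} saw that the chiral term removes this obstruction. This raises a basic question: which topological classes then contain solutions, and how many?

The energy minimizer with $N=1$, the {\it chiral skyrmion}, is now well understood. Its existence was proved in \cite{Mel,DM}. For $k\ll1$, the co-rotational solution was shown to be stable in \cite{LM}, and its distance from a harmonic map was estimated in \cite{GW}; see also \cite{BMS}. Very recently the minimizer was shown to be co-rotational and unique up to translation, in wide ranges of the parameters \cite{Duan,DMSS,Li}.

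Much less is known in other degrees. Minimizers of higher degree exist on suitable bounded domains \cite{MSS}, where the boundary confines them. For the special potential $U^2$, there are explicit solutions with $N\le1$ at one critical value of the coupling \cite{BRS}, while below that value no class with $N\ne0,1$ contains a minimizer \cite{IMRS}. Solitons of many degrees have been found numerically when the chiral term is fairly strong \cite{RK,Fos}. To our knowledge, no finite-energy solution of \eqref{EL} on $\R^2$ with $N\neq0,1$ has been proved to exist.

\subsection{Bubbles}

Write $z=x_1+ix_2$, and let $S:\C\cup\{\infty\}\to\S^2$ be the inverse stereographic projection
\[
 m=S(w)\quad\Longleftrightarrow\quad m_2+im_1=\la w,\quad m_3=\la-1,\qquad \la=\la(w):=\frac2{1+|w|^2}.
\]
Then $|dS_w\zeta|=\la|\zeta|$ and $U=\la|w|^2$. As checked in Section~\ref{stereo}, $\E'(S(w))=-4\,dS_w\,\cR(w)$, where
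\begin{equation}\label{R}
 \cR(w)=\frac14(\Delta w-w)-\la\bar w\,w_zw_\bz-\frac{k\la}4\big(\bar w\,w_z-w\,w_\bz\big)+\frac\al4Uw .
\end{equation}
The harmonic maps $S(c/z)$ and $S(c/\bz)$ have size $|c|$, exchange energy $4\pi$, and Skyrmion numbers $+1$ and $-1$. We call them {\it skyrmion} and {\it antiskyrmion} bubbles. The solutions of $\Delta w=w$ with the same poles are the dipoles
\[
 \Gamma_+(z):=-2\p_zK_0(|z|)=K_1(|z|)\frac{\bz}{|z|},\qquad \Gamma_-:=\overline{\Gamma_+},
\]
where the $K_p$ are the modified Bessel functions.

A {\it configuration} consists of a finite set $I=I_+\sqcup I_-$, distinct {\it centres} $y_i\in\C$, and {\it amplitudes} $c_i\in\C\setminus\{0\}$, for $i\in I$. It defines a map
\begin{equation}\label{ansatz}
 m_0:=S(w_0),\qquad w_0(z):=\sum_{i\in I_+}c_i\Gamma_+(z-y_i)+\sum_{i\in I_-}c_i\Gamma_-(z-y_i).
\end{equation}
The natural size $\rho_0$ of a skyrmion is the small root of
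\begin{equation}\label{rho0}
 k=2\rho_0\La,\qquad \La:=\log\frac2{\rho_0}-\gamma-\frac{1+\al}2,
\end{equation}
where $\gamma$ is Euler's constant. To leading order this is the parameter relation of \cite{GW}. Note that $\La=(1+o(1))\log(1/k)$ as $k\to0$.

\subsection{Main results}

We call two solutions {\it geometrically distinct} if their third components do not differ by an isometry of $\R^2$. Such solutions are not related by translations, rotations or reflections.

\begin{thm}\label{main}
For every $A>0$ there is $k_0>0$ with the following property. If $0<k\le k_0$ and $-A\le\al\le1$, then for every $N\in\Z$ equation \eqref{EL} has infinitely many geometrically distinct smooth solutions with $m-\hat k\in H^2(\R^2)$ and Skyrmion number $N$. For all sufficiently large $E$, at least $e^{E/30}$ of them have energy at most $E$.
\end{thm}

The threshold $k_0$ does not depend on $N$ or $E$. One fixed equation has all of these solutions.

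The solutions are straight chains with sites $s=0,1,\dots,2n$. Even sites carry skyrmions and odd sites carry antiskyrmions. Each site holds one bubble, or two placed symmetrically about the axis of the chain. Put $J=\lceil\La\rceil$. A word $(\nu_0,\dots,\nu_{2n})\in\{1,2\}^{2n+1}$, with $n\ge1$, is {\it allowed} if all its entries equal $1$, or if
\[
 n\ge2J\qquad\mbox{and}\qquad \nu_s=1\ \mbox{ whenever } s\le J \mbox{ or } s\ge 2n-J .
\]

\begin{thm}\label{chains}
Let $k,\al$ be as in Theorem~\ref{main}. For every allowed word there are real numbers $x_0<\dots<x_{2n}$ and $t_s$ with
\[
 \frac{\La^{-1/3}}{\log\La}\le x_s-x_{s-1}\le\La^{-1/6}\log^2\La,\qquad \La^{-2}\le t_s\le\La^{-7/20},
\]
and a configuration as follows. Its centres are $x_s$ if $\nu_s=1$, and $x_s\pm it_s$ if $\nu_s=2$. For even $s$ they belong to $I_+$ and have amplitudes $\rho_0(1+o(1))$. For odd $s$ they belong to $I_-$ and have amplitudes $o(\rho_0)$. Equation \eqref{EL} has a smooth solution $m$, with $m-\hat k\in H^2$, such that
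\[
 \|m-m_0\|_{L^\infty}\le k^2\La^C,\qquad N(m)=\sum_s(-1)^s\nu_s,\qquad \E(m)=(4\pi+o(1))\sum_s\nu_s .
\]
The constant $C$, and the terms $o(\cdot)$ as $k\to0$, are uniform in the word and in $\al$.
\end{thm}

\begin{rem}
The word $(1,1,1)$ gives a solution with $N=1$ and energy $12\pi+o(1)$ which is not co-rotational. So the symmetry of minimizers proved in \cite{Duan,DMSS,Li} does not extend to critical points, however weak the chiral term is.
\end{rem}

\begin{rem}
We expect the chains to be saddle points, and we prove nothing about their stability. The method requires $k$ to be small.
\end{rem}

The mechanism is the following. Two skyrmions repel each other. An isolated small antiskyrmion gains no chiral energy at leading order, and shrinks. In the tail of a skyrmion, however, it acquires a definite size, much as a polarizable particle acquires a dipole moment, and it is then attracted to the skyrmion. This attraction is weaker than the repulsion by a factor $1/\La$, but it is more singular at short range. The two balance at distances which are negative powers of $\La$, far larger than the bubbles.

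The main difficulty is to let the number of bubbles tend to infinity with $k$ fixed. It arises in three places. First, the linear theory must be uniform. We prove a coercivity estimate which loses only powers of $\La$, and then localize it. Second, errors in the forces must not add up along the chain. We therefore solve for the tension across each gap, which conservation of the stress tensor makes a local quantity. Third, each bubble feels the repulsion of many others, and the balance equations have no explicit solution. We solve them by Brouwer's theorem and a priori bounds.

Theorem~\ref{main} is an analogue of Taubes' theorem \cite{Tau} on non-minimal Yang--Mills--Higgs fields in every topological class, although the proof is quite different. Closer in method are the non-radial Ginzburg--Landau solutions of Ting and Wei \cite{TW}, and the gluing of bubbles in \cite{CM,DPW}. The description of distant skyrmions as dipoles comes from the physics literature \cite{PSZ,Fos}, and chains of Skyrmions and anti-Skyrmions in the three-dimensional Skyrme model were studied numerically in \cite{ST}. Deriving balance conditions from conservation laws is a familiar idea in geometric gluing \cite{Kap}.

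\subsection{Organization}

Section~\ref{reduction} reduces \eqref{EL}, near any well-separated configuration, to finitely many balance conditions. Section~\ref{balanced} solves these conditions for chains and proves both theorems. Several computations, and the proof of coercivity, are deferred to Section~\ref{appendices}.

\medskip
\noindent{\bf Remarks on notation}:

$\bullet$ $k$ is always sufficiently small. Constants depend only on $A$, and never on the configuration or its cardinality.

$\bullet$ $X\lec Y$ means $X\le CY$. We write $X\lel Y$ for $X\le\La^CY$, and $X=\tO(Y)$ for $|X|\lel Y$. Thus $\tO(k^\delta)=o(1)$ for each $\delta>0$.

$\bullet$ $d(x)$ is the distance from $x$ to the set of centres. Near a given centre, $r=|x-y_i|$.

\section{Reduction to Balance Conditions}\label{reduction}

\subsection{Approximate solutions}

Write $c_i=\rho_0b_i$ and $\rho_i=|c_i|$. Throughout this section the configuration is {\it admissible}, meaning that
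\begin{equation}\label{admissible}
 \La^{-2}\le|b_i|\le2,\qquad |y_i-y_j|\ge\La^{-2}\quad(i\ne j),\qquad |\Im y_i|\le1 .
\end{equation}
A unit disc then contains $\tO(1)$ centres. Put $\sigma=\La^{-2}/4$ and $D_i=B(y_i,\sigma)$. Let $\Phi_i$ be the bubble $S(c_i/(z-y_i))$ if $i\in I_+$, and $S(c_i/(\bz-\bar y_i))$ if $i\in I_-$. Then
\[
 |\nabla\Phi_i|^2=8\om_i,\qquad \om_i:=\frac{\rho_i^2}{(\rho_i^2+r^2)^2}.
\]
The next lemma is proved in Section~\ref{approx}.

\begin{lem}\label{ansatzlem}
The map $m_0$ is $C^2$, and $N(m_0)=|I_+|-|I_-|$. On $D_i$,
\begin{equation}\label{inside}
 |m_0-\Phi_i|\lel k,\quad |\nabla(m_0-\Phi_i)|\lel k(1+\sqrt{\om_i}),\quad U(m_0)\lel k\sqrt{\om_i},\quad
 |\E'(m_0)|\lel\frac{k^3}{(r+k)^3}.
\end{equation}
Outside the discs $D_i$,
\begin{equation}\label{outside}
 |w_0|+|\nabla w_0|\lel k\,e^{-d/2},\qquad |\E'(m_0)|\lel k^3e^{-d/2}.
\end{equation}
\end{lem}

In particular $|\nabla m_0|\lel1/k$, and $\nabla m_0$ has $L^2$ norm $\tO(1)$ on each unit disc.

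We use three elementary inequalities, in which $B$ is a unit disc:
\begin{gather}
 \int_{D_i}\om_i|\xi|^2\lel\|\xi\|_{H^1(D_i)}^2,\label{hardy}\\
 \|\xi\|_{L^\infty(B)}\lel\|\xi\|_{H^1(B)}+k\|\nabla^2\xi\|_{L^2(B)},\qquad
 \int_B|g||\xi|\lel\big(\|g\|_{L^1(B)}+k\|g\|_{L^2(B)}\big)\|\xi\|_{H^1(B)}.\label{BG}
\end{gather}
For \eqref{hardy}, radial integration bounds the mean of $\xi$ over the circle of radius $r$ by $\tO(|\log r|^{1/2})\|\xi\|_{H^1(D_i)}$. The deviation from the mean is handled by Poincar\'e's inequality on circles, since $\om_i\le r^{-2}$. For \eqref{BG}, extend $\xi$ to $\R^2$ and split it at frequency $1/k$.

\subsection{Linear estimates}

Call $\xi:\R^2\to\R^3$ {\it tangent} if $\xi\cdot m_0=0$. The linearization of \eqref{EL} on tangent fields is
\[
 \cL\xi=P_{m_0}M\xi-\ell(m_0)\xi,
\]
where
\[
 M\xi:=-\Delta\xi+k\nabla\times\xi-\al\xi_3\hat k,\qquad
 \ell(m):=|\nabla m|^2+k\,m\cdot\nabla\times m-(1-\al U)m_3 .
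\]
Let $Q$ be the symmetric bilinear form of $\cL$. A tangent field satisfies $\xi_3^2\le2U|\xi|^2$. So Lemma~\ref{ansatzlem} and \eqref{hardy} give
\begin{equation}\label{Q}
 Q(\xi,\eta)=\int(\nabla\xi\cdot\nabla\eta+\xi\cdot\eta)-\sum_i\int_{D_i}8\om_i\,\xi\cdot\eta
 +\tO(k)\|\xi\|_{H^1}\|\eta\|_{H^1}.
\end{equation}
If $\eta$ is supported in $D_i$, the norms may be taken over $D_i$.

Translating $\Phi_i$ and varying its amplitude produce four Jacobi fields
\[
 Z_{i1}=\rho_i\p_1\Phi_i,\quad Z_{i2}=\rho_i\p_2\Phi_i,\quad
 Z_{i3}=\rho_i\frac{\p\Phi_i}{\p\Re c_i},\quad Z_{i4}=\rho_i\frac{\p\Phi_i}{\p\Im c_i}.
\]
They are orthogonal in $L^2(\om_idx)$, with norms that are positive absolute constants. They satisfy $|Z_{ip}|\lec\rho_i/(r+\rho_i)$ and $|\nabla Z_{ip}|\lec\sqrt{\om_i}$. Fix a cut-off $\chi$ equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put
\[
 \chi_i=\chi(r/\sigma),\qquad Y_{ip}=\chi_iP_{m_0}Z_{ip},\qquad \tau_{ip}(\xi)=\int\om_iY_{ip}\cdot\xi .
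\]

\begin{lem}\label{coercive}
Every tangent $\xi\in H^1(\R^2)$ satisfies
$\|\xi\|_{H^1}^2\lel Q(\xi,\xi)+\sum_{i,p}\tau_{ip}(\xi)^2$.
\end{lem}

The proof is in Section~\ref{coercivity}. We localize this estimate with exponential weights, in the manner of Combes and Thomas \cite{CT}. For $\mu=\La^{-C_0}$, with $C_0$ a large constant, define
\[
\begin{split}
 \|\xi\|_X&=\sup_x e^{\mu d(x)}\big(\|\xi\|_{H^1(B(x,1))}+k\|\nabla^2\xi\|_{L^2(B(x,1))}\big),\\
 \|g\|_Y&=\sup_x e^{\mu d(x)}\big(\|g\|_{L^1(B(x,1))}+k\|g\|_{L^2(B(x,1))}\big).
\end{split}
\]
Since $I$ is finite, $X\subset H^2$ and $Y\subset L^2$.

\begin{lem}\label{linear}
For every tangent $g\in Y$, the equation
\[
 \cL\xi+\sum_{i,p}\tau_{ip}(\xi)\,\om_iY_{ip}=g
\]
has a unique tangent solution $\xi\in H^1$, and $\|\xi\|_X\lel\|g\|_Y$.
\end{lem}

\begin{proof}
Existence and uniqueness follow from Lemma~\ref{coercive} and the Lax--Milgram theorem. Fix $x_*$ and test the equation with $\phi^2\xi$, where $\phi=\exp(-2\mu\sqrt{1+|x-x_*|^2})$. We have
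\[
 Q(\xi,\phi^2\xi)=Q(\phi\xi,\phi\xi)-\int|\nabla\phi|^2|\xi|^2 .
\]
On $D_i$ the weight varies by a factor $1+O(\mu)$, so by \eqref{hardy},
\[
 \tau_{ip}(\xi)\tau_{ip}(\phi^2\xi)=\tau_{ip}(\phi\xi)^2+O(\mu\La^C)\|\phi\xi\|^2_{H^1(D_i)},
\]
with $C$ independent of $C_0$. We fix $C_0$ so large that Lemma~\ref{coercive} absorbs both errors. Summing \eqref{BG} over a covering by unit discs, and using $d(x)\ge d(x_*)-|x-x_*|$, we get
\[
 \|\xi\|_{H^1(B(x_*,3))}\lec\|\phi\xi\|_{H^1}\lel e^{-\mu d(x_*)}\|g\|_Y .
\]

The equation gives the tangential part of $\Delta\xi$. The normal part is $m_0\cdot\Delta\xi=-2\nabla m_0\cdot\nabla\xi-\Delta m_0\cdot\xi$, and $|P_{m_0}\Delta m_0|\lel1$ by Lemma~\ref{ansatzlem}. Hence
\[
 |\Delta\xi|\lel|g|+(1+|\nabla m_0|)|\nabla\xi|+(1+|\nabla m_0|^2)|\xi|+\sum_{i,p}|\tau_{ip}(\xi)|\chi_i\om_i .
\]
Now use $k|\nabla m_0|\lel1$, $k\|\om_i\|_{L^2}\lel1$ and \eqref{hardy}. These give $k\|\Delta\xi\|_{L^2(B(x_*,2))}\lel e^{-\mu d(x_*)}\|g\|_Y$, and the interior $H^2$ estimate finishes the proof.
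\end{proof}

\subsection{Remainder estimate}

The energy is invariant under the reflection
\begin{equation}\label{reflection}
 m(x_1,x_2)\mapsto(-m_1,m_2,m_3)(x_1,-x_2),\qquad\mbox{that is,}\qquad w(z)\mapsto\overline{w(\bz)} .
\end{equation}
It acts on configurations by $(y_i,c_i)\mapsto(\bar y_i,\bar c_i)$.

\begin{prop}\label{remainder}
There is a unique tangent $\xi$ with $\|\xi\|_X\le k$ such that $m:=\sqrt{1-|\xi|^2}\,m_0+\xi$ satisfies
\begin{equation}\label{projected}
 P_{m_0}\E'(m)=-\sum_{i,p}\tau_{ip}(\xi)\,\om_iY_{ip}.
\end{equation}
It obeys $\|\xi\|_X+\|\xi\|_{L^\infty}\lel k^2$. For fixed $I_\pm$, it depends continuously on the configuration, in $H^1\cap L^\infty$. If the configuration is invariant under \eqref{reflection}, so is $m$.
\end{prop}

\begin{proof}
With $q=\sqrt{1-|\xi|^2}-1$, we have $P_{m_0}\E'(m)=\E'(m_0)+\cL\xi+\cN(\xi)$, where
\[
 \cN(\xi)=P_{m_0}M(qm_0)-\big(\ell(m)-\ell(m_0)\big)\xi .
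\]
The projection removes the term containing $\Delta q$. Thus, for $|\xi|\le\frac12$,
\[
 |\cN(\xi)|\lel(1+|\nabla m_0|^2)|\xi|^2+|\nabla\xi|^2,
\]
and the corresponding bound holds for differences. By \eqref{BG} and the inequality $\|\nabla\xi\|_{L^4(B)}^2\lec\|\nabla\xi\|_{L^2(B)}\|\nabla\xi\|_{H^1(B)}$,
\begin{equation}\label{nonlinear}
 \|\cN(\xi)-\cN(\tilde\xi)\|_Y\lel(\|\xi\|_X+\|\tilde\xi\|_X)\|\xi-\tilde\xi\|_X
\end{equation}
on the ball of radius $k$ in $X$. Lemma~\ref{ansatzlem} gives $\|\E'(m_0)\|_Y\lel k^2$. Lemma~\ref{linear} and the contraction principle now give existence, uniqueness and the bound.

Along a convergent sequence of configurations, the solutions are bounded in $H^2$ and decay uniformly. They are therefore precompact in $H^1\cap L^\infty$. Each limit solves the limiting problem, so uniqueness gives continuity. Uniqueness also gives the symmetry, because $\sum\tau_{ip}^2$ is invariant under \eqref{reflection}.
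\end{proof}

\subsection{Balance conditions}

For the map $m$ of Proposition~\ref{remainder}, define $a_i\in\C$ and $F_i\in\R^2$ by
\[
 a_i=\frac1{8\pi\rho_0\rho_i}\int\E'(m)\cdot(Y_{i3}+iY_{i4}),\qquad
 F_i^j=-\frac1{8\pi\rho_0^2}\int_{D_i}\E'(m)\cdot\p_jm .
\]
They play the role of derivatives of the energy in $b_i$ and $y_i$. The field acting on the $i$-th bubble is
\begin{equation}\label{field}
 f_i(z):=\sum_{j\ne i}b_jG_{ij}(z-y_j),\qquad
 G_{ij}(z):=\begin{cases}K_0(|z|)& i,j\mbox{ of the same type},\\
 K_2(|z|)\,z^2/|z|^2& i\in I_+,\ j\in I_-,\\
 K_2(|z|)\,\bz^2/|z|^2& i\in I_-,\ j\in I_+.\end{cases}
\end{equation}
Let $H_i$ be the sum $w_0$ with its $i$-th term removed. Since $4\p_\bz^2K_0=K_2z^2/|z|^2$,
\begin{equation}\label{fH}
 \rho_0f_i=-2\p_\bz H_i\quad(i\in I_+),\qquad \rho_0f_i=-2\p_zH_i\quad(i\in I_-).
\end{equation}

\begin{prop}\label{balance}
The quantities $a_i$ and $F_i$ depend continuously on the configuration. If they all vanish, then $m$ solves \eqref{EL}. Moreover $\sum_iF_i=0$, and
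\begin{align}
 a_i&=b_i(\La-\log|b_i|)-\La\,\mathbf 1_{i\in I_+}+f_i(y_i)+\tO(k),\label{amp}\\
 F_i&=\nabla\Re(\bar b_if_i)(y_i)+\tO(k).\label{force}
\end{align}
If a vertical line has distance at least $2\sigma$ from all centres, and divides them into a left and a right group, then
\begin{equation}\label{cut}
 \sum_{i\ \rm right}F_i=\sum_{i\ \rm right}\ \sum_{j\ \rm left}\Re\big(\bar b_ib_j\nabla G_{ij}(y_i-y_j)\big)+\tO(k).
\end{equation}
\end{prop}

The error in \eqref{cut} does not grow with the number of bubbles.

\begin{proof}
Because $|m-m_0|\lel k^2$, the projection $P_{m_0}$ is invertible on $T_m\S^2$, with inverse $\tO(k^2)$-close to the identity. So \eqref{projected} expresses $\E'(m)$ through $m$ and the numbers $\tau_{ip}=\tau_{ip}(\xi)$. This gives continuity, and shows that $\E'(m)=0$ outside the discs $D_i$.

We have $\|\nabla(m-\Phi_i)\|_{L^2(D_i)}\lel k$ and $\rho_i\|\om_i\|_{L^2}\lec1$. Hence the integrals over $D_i$ of $\E'(m)$ against $\rho_i\p_1m$, $\rho_i\p_2m$, $Y_{i3}$, $Y_{i4}$ are
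\[
 -\tau_{ip}\int\om_i|Z_{ip}|^2+\tO(k)\max_{p'}|\tau_{ip'}|,\qquad p=1,\dots,4 .
\]
If $a_i=0$ and $F_i=0$, it follows that $\tau_{ip}=0$ for all $p$, and so $\E'(m)=0$ on $D_i$.

Formula \eqref{amp} is computed in Section~\ref{amplitude}. For the forces, let $e$ be the integrand in \eqref{energy}, and introduce the stress tensor
\[
 \Theta_{lj}=e\,\delta_{lj}-\frac{\p e}{\p(\p_lm)}\cdot\p_jm,\qquad \p_l\Theta_{lj}=\E'(m)\cdot\p_jm .
\]
If $\phi$ is bounded and Lipschitz, and equals a constant $\phi_i$ on each $D_i$, then
\begin{equation}\label{stress}
 8\pi\rho_0^2\sum_i\phi_iF_i^j=\int\Theta_{lj}\,\p_l\phi .
\end{equation}
Taking $\phi=1$ gives $\sum F_i=0$.

Outside the discs, compare $\Theta$ with
\[
 \Theta^0_{lj}=2(|\nabla w_0|^2+|w_0|^2)\delta_{lj}-4\Re(\p_l\bar w_0\,\p_jw_0).
\]
The tensor $\Theta$ vanishes to second order in $(m-\hat k,\nabla m)$. So \eqref{outside} and Proposition~\ref{remainder} give
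\begin{equation}\label{stresserr}
 \|\Theta-\Theta^0\|_{L^1(B(x,1)\setminus\bigcup D_i)}\lel k^3e^{-\mu d(x)} .
\end{equation}
Also $\p_l\Theta^0_{lj}=4\Re((\bar w_0-\Delta\bar w_0)\p_jw_0)$, which vanishes away from the centres.

We compute the flux of $\Theta^0$ out of a small circle about $y_i$. Let $i\in I_+$, and write $w_0=c_i\Gamma_++H_i$. The part quadratic in $H_i$ is smooth and divergence-free, and the part quadratic in $\Gamma_+$ is even about $y_i$. Neither contributes. Since $(1-\Delta)\Gamma_+=-4\pi\p_z\delta$, the mixed part has flux
\[
 16\pi\,\p_j\Re(\bar c_i\,\p_\bz H_i)(y_i)=-8\pi\rho_0^2\,\p_j\Re(\bar b_if_i)(y_i).
\]
For $i\in I_-$, exchange $z$ and $\bz$. Therefore
\[
 \int\Theta^0_{lj}\,\p_l\phi=8\pi\rho_0^2\sum_i\phi_i\,\p_j\Re(\bar b_if_i)(y_i).
\]

To get \eqref{force}, use this with \eqref{stress} and \eqref{stresserr}, taking $\phi=1$ on $D_i$ and supported in $B(y_i,2\sigma)$. To get \eqref{cut}, take $\phi=\phi(x_1)$ rising from $0$ to $1$ within distance $\sigma$ of the line. Since $d(x)\ge|x_2|-1$, the error \eqref{stresserr} sums to $\tO(k^3)$ along the line. The terms with both $i$ and $j$ on the right cancel in pairs, because $G_{ji}=\overline{G_{ij}}$ and these kernels are even.
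\end{proof}

\section{Balanced Chains}\label{balanced}

We now prove Theorem~\ref{chains}. Fix an allowed word.

\subsection{Parameters and the fixed point}

Put $L=\log\La$ and
\[
 g_-=\La^{-1/3}L^{-1},\qquad g_*=\La^{-2/7},\qquad g_+=\La^{-1/6}L^2,\qquad t_-=\La^{-2},\qquad t_+=\La^{-7/20}.
\]
Thus $t_+\ll g_-\ll g_*\ll g_+\ll1$. Let $x_0=0$, and let $g_s=x_s-x_{s-1}$, for $1\le s\le2n$, be the {\it gaps}. If the word contains a $2$, call the gaps with $J<s\le2n-J$ {\it inner}. All other gaps are {\it outer}. Both gaps next to a doubled site are inner.

Our unknowns range over the following compact convex product $\mathcal K$:
\begin{itemize}
\item $g_s\in[g_-,g_*]$ for inner gaps, and $g_s\in[g_-,g_+]$ for outer gaps;
\item $t_s\in[t_-,t_+]$ for each doubled site;
\item $\theta_s$ with $|\theta_s|\le\frac12$, real if $\nu_s=1$ and complex if $\nu_s=2$.
\end{itemize}
Place the centres as in Theorem~\ref{chains}, and set
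\[
 b_s=1+\theta_s\quad(s\mbox{ even}),\qquad
 b_s=-\frac{\kappa_s}\La(1+\theta_s),\quad \kappa_s:=\sum_{s'\ \rm even}\nu_{s'}K_2(|x_s-x_{s'}|)\quad(s\mbox{ odd}).
\]
The single or upper centre at site $s$ gets amplitude $\rho_0b_s$, and the lower centre gets $\rho_0\bar b_s$.

The $K_p$ are positive and decay exponentially. As $x\to0$, we have $K_0\sim|\log x|$, $K_1\sim1/x$ and $K_2\sim2/x^2$. Also $K_0'=-K_1$ and $K_2'=-K_1-2K_2/x$. Summing over the distances from one site to all the others therefore gives
\begin{equation}\label{sums}
 \sum K_0\lec g_-^{-1},\qquad \sum K_1\lec g_-^{-1}L,\qquad \sum K_p\lec g_-^{-p}\quad(p=2,3,4).
\end{equation}
In particular, for odd $s$,
\begin{equation}\label{kappa}
 g_s^{-2}+g_{s+1}^{-2}\lec\kappa_s\lec g_-^{-2},\qquad |b_s|\lec\La^{-1/3}L^2 .
\end{equation}
So every point of $\mathcal K$ gives an admissible configuration, invariant under \eqref{reflection}. Since $t_+=o(g_-)$, the values of $G_{ij}$ and $\p_1G_{ij}$ between centres at different sites equal their values on the real axis, up to factors $1+o(1)$.

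Let $a_s$ be the value of $a_i$ at the single or upper centre of site $s$. At a doubled site let $V_s=F_i^2$ for the upper centre. Define the {\it tension} $T_s$ as the sum of $F_i^1$ over all centres to the right of gap $s$.

By symmetry, $a_s$ is real and $F_i^2=0$ at a single site. At a doubled site, the values of $a_i$ and $F_i$ at the lower centre are the reflections of those at the upper one. As $\sum F_i=0$, it suffices to solve
\begin{equation}\label{goal}
 a_s=0,\qquad T_s=0,\qquad V_s=0 .
\end{equation}

Let $\cV$ be the continuous vector field on $\mathcal K$ with component $(-1)^{s+1}a_s$ along $\theta_s$, component $T_s$ along $g_s$, and component $-V_s$ along $t_s$. Let $\Pi$ be the nearest-point projection onto $\mathcal K$. By Brouwer's theorem, $u\mapsto\Pi(u+\cV(u))$ has a fixed point. At this point, for each factor of $\mathcal K$,
\begin{equation}\label{alternative}
 \begin{array}{c}\mbox{either the component of $\cV$ vanishes, or the variable lies on the}\\
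 \mbox{boundary of the factor and the component is an outward normal.}\end{array}
\end{equation}
We work at this point from now on, and exclude the second alternative for each variable in turn.

\subsection{Amplitudes}

At an even site, \eqref{sums} and \eqref{kappa} give $|f_i(y_i)|\le\La^{1/3+o(1)}$. So \eqref{amp} reads
\[
 a_s/\La=\theta_s+o(1).
\]
Thus $-a_s$ points inward when $|\theta_s|=\frac12$. By \eqref{alternative}, $a_s=0$ and $\theta_s=o(1)$.

At an odd site, the even sites now contribute $\kappa_s(1+o(1))$ to $f_i(y_i)$. The other antiskyrmions contribute $O(L^3)=o(\kappa_s)$. Hence $-a_s/\kappa_s=\theta_s+o(1)$, and the same argument applies. We conclude that
\begin{equation}\label{theta}
 a_s=0\quad\mbox{and}\quad\theta_s=o(1)\qquad\mbox{for all }s .
\end{equation}

\subsection{Gaps}

Sum over pairs of sites $p,q$ on opposite sides of gap $s$, and define the attraction and the pressure by
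\[
 \cA_s=\sum_{p\ {\rm odd},\ q\ {\rm even}}\nu_p\nu_q|b_p|\,|K_2'(|x_p-x_q|)|,\qquad
 \cP_s=\sum_{p<q\ \rm both\ even}\nu_p\nu_qK_1(x_q-x_p).
\]
The chain ends in even sites. So each odd site has an even neighbour on the side away from the gap, at distance at most $g_+$. We compare sums by passing to this neighbour, using
\begin{equation}\label{shift}
 K_1(x)\lec(1+g_+/x)\,K_1(x+2g_+).
\end{equation}
This shows that pairs of odd sites contribute $O(\La^{-2/3}L^4g_+/g_-)\cP_s=o(\cP_s)$ to \eqref{cut}. Also $\cP_s\ge K_1(2g_+)\ge1$. Therefore \eqref{cut} and \eqref{theta} give
\begin{equation}\label{tension}
 T_s=(1+o(1))\cA_s-(1+o(1))\cP_s .
\end{equation}
Keeping only the nearest pair in $\cA_s$, and counting pairs in $\cP_s$, we have
\begin{equation}\label{APbounds}
 \cA_s\gec\La^{-1}g_s^{-5},\qquad \cP_s\lec\sum_{j\ge1}jK_1(jg_-)\lec g_-^{-2}.
\end{equation}

\medskip\noindent{\it No gap equals $g_-$.}
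If $g_s=g_-$, then $\cA_s\gec L^3g_-^{-2}\gg\cP_s$. So $T_s>0$, contrary to \eqref{alternative}. Consequently each gap either has $T_s=0$ or takes its largest permitted value.

\medskip\noindent{\it No outer gap equals $g_+$.}
If $g_s=g_+$, all distances in $\cA_s$ are at least $g_+$. Since $|K_2'(x)|\lec(1+x^{-2})K_1(x)$, \eqref{kappa} and \eqref{shift} give
\[
 \cA_s\lec\La^{-1/3}L^2g_+^{-2}\cP_s=L^{-2}\cP_s .
\]
So $T_s<0$, contrary to \eqref{alternative}.

\medskip\noindent{\it No inner gap equals $g_*$.}
Suppose $g_s=g_*$, and write $\cP=\cP_s$. On one side of this gap there are at least $J$ consecutive inner gaps, and hence $\gec1/g_*$ even sites within distance $1$. On the other side there are $\gec1/g_+$ such sites. Thus
\begin{equation}\label{pressure}
 \cP\gec(g_*g_+)^{-1}=\La^{19/42}L^{-2}.
\end{equation}

Let $x\ge g_*$, and let $s'$ be a gap within distance $x$ of gap $s$. A pair counted in $\cP_{s'}$ but not in $\cP_s$ has a member among the $O(x/g_-)$ sites between the two gaps. By \eqref{sums},
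\[
 \cP_{s'}\le\cP+Cxg_-^{-2}L\lec\cP x/g_*,
\]
because $g_*g_-^{-2}L=\La^{16/42}L^3\ll\cP$. If $T_{s'}=0$, then \eqref{tension} and \eqref{APbounds} yield
\begin{equation}\label{lowergap}
 g_{s'}\gec h(x):=(\La\cP x/g_*)^{-1/5}.
\end{equation}
By \eqref{pressure},
\begin{equation}\label{hsmall}
 h(g_*)\le\La^{-61/210+o(1)}=o(g_*).
\end{equation}
So \eqref{lowergap} also holds if $g_{s'}$ takes its largest permitted value.

It follows that $O(x/h(x))$ sites lie within distance $x$ of gap $s$. For an odd site $p$ among them, a dyadic decomposition and the bound $K_2(y)\lec y^{-2}$ give
\[
 \kappa_p\lec h(2x)^{-2}+\sum_{j\ge1}\frac1{2^jx\,h(2^jx)}\lec h(x)^{-2}.
\]
Since $|K_2'(y)|\lec y^{-3}$, the pairs at mutual distance in $[x,2x)$ contribute at most
\[
 C\Big(\frac x{h(x)}\Big)^2\frac1{\La h(x)^2}\,\frac1{x^3}=\frac C{\La x\,h(x)^4}
\]
to $\cA_s$. The right side is proportional to $x^{-1/5}$. Summing over $x=2^jg_*$, $j\ge0$, we get
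\[
 \cA_s\lec\frac1{\La g_*h(g_*)^4}=\frac{h(g_*)}{g_*}\,\cP=o(\cP)
\]
by \eqref{hsmall}. Again $T_s<0$, contrary to \eqref{alternative}.

Thus $T_s=0$ for every $s$.

\subsection{Doubled sites}

Fix a doubled site $s$, and write $t=t_s$ and $b=b_s$. Let $u(y)+iv(y)$ be the part of the field \eqref{field} at the point $x_s+iy$ which is due to the other sites. By symmetry, $u$ is even and $v$ is odd. The partner centre adds $\bar bK_0(2t)$ to $f_i(y_i)$. So the imaginary part of the equation $a_s=0$ gives
\[
 \Im b=-(1+o(1))\,v(t)/\La+\tO(k).
\]
Inserting this in \eqref{force}, and using \eqref{theta}, we find
\begin{equation}\label{V}
 V_s=-(1+o(1))\frac{|b|^2}{2t}+(\Re b)\,u'(t)-(1+o(1))\frac{v(t)v'(t)}\La+\tO(k).
\end{equation}
We use $u'(0)=v(0)=0$, together with bounds on $u''$ and $v'$ over $|y|\le t$.

\medskip\noindent{\it The case $t=t_-$.}
The neighbouring gaps are inner, so $|b|\gec\La^{-1}g_*^{-2}=\La^{-3/7}$ and $|b|^2/t\gec\La^{8/7}$. By \eqref{sums}, $|u''|\lec g_-^{-4}$ and $|v'|\lec g_-^{-3}$, so the other terms in \eqref{V} are $o(1)$. Hence $V_s<0$, contrary to \eqref{alternative}.

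\medskip
For $t=t_+$, note that either kernel $G$ joining opposite types satisfies, at a real point at distance $x$ from the origin,
\[
 -\p_2^2\Re G=D(x):=\frac{K_1(x)}x+\frac{6K_2(x)}{x^2},\qquad |\p_2\Im G|=\frac{2K_2(x)}x .
\]
For $x\le1$ these quantities are comparable to $x^{-4}$ and $x^{-3}$, while $|\nabla^jG|\lec x^{-2-j}$. So the heights of the centres, and the factors $1+\theta_{s'}$, cause relative errors $o(1)$ in the contributions of sites of opposite type within distance $1$. All sites beyond distance $1$ together contribute $O(g_-^{-1})$ to $u''$ and $v'$.

\medskip\noindent{\it The case $t=t_+$, with $s$ even.}
The odd sites within distance $1$ contribute positively to $u''$. An adjacent one contributes $\gec\La^{-1}g_*^{-6}=\La^{5/7}$. The even sites contribute $O(g_-^{-2})=o(\La^{5/7})$. Hence $u''\gec\La^{5/7}$. Also $|v'|\le\La^{2/3+o(1)}$, by \eqref{sums} and \eqref{kappa}. So
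\[
 V_s/t\ge c\La^{5/7}-\La^{7/10}-\La^{1/3+o(1)}>0 .
\]

\medskip\noindent{\it The case $t=t_+$, with $s$ odd.}
Put $\kappa=\kappa_s$ and $\delta=\sum_{s'\,\rm even}\nu_{s'}D(|x_s-x_{s'}|)\gec\La^{8/7}$. The odd sites contribute at most $\La^{1/3+o(1)}$ to $u''$ and $v'$. Thus $u''=-(1+o(1))\delta$. By Cauchy--Schwarz,
\[
 \Big(\sum_{s'\,\rm even}\nu_{s'}\frac{2K_2(|x_s-x_{s'}|)}{|x_s-x_{s'}|}\Big)^2\le\frac23\kappa\delta,
\]
and so $|v'|^2\le(\frac23+o(1))\kappa\delta$. Since $\Re b=-(1+o(1))\kappa/\La$,
\[
 \frac{V_s}t\ge\frac\kappa\La\Big[\Big(\frac13-o(1)\Big)\delta-\frac{\kappa}{\La t^2}\Big]>0,
\]
because $\kappa/(\La t^2)\le\La^{11/30+o(1)}$.

\medskip
In both cases $V_s>0$, contrary to \eqref{alternative}. Hence $V_s=0$, and \eqref{goal} is proved.

\subsection{Degree, energy and number of solutions}

By Proposition~\ref{balance}, $m$ solves \eqref{EL}. Since $m-\hat k\in H^2$, elliptic regularity shows that $m$ is smooth. It is uniformly close to $m_0$, and both maps tend to $\hat k$ at infinity. So $N(m)=N(m_0)=\sum(-1)^s\nu_s$.

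By Lemma~\ref{ansatzlem} and Proposition~\ref{remainder}, each disc $D_i$ carries energy $4\pi+\tO(k)$, and the rest of the plane carries $\tO(k^2)|I|$. This proves Theorem~\ref{chains}.

\begin{proof}[Proof of Theorem~\ref{main}]
The set $\{m_3\le0\}$ contains the centres and lies within distance $\tO(k)$ of them. So it determines the centres up to errors $\tO(k)$. Two centres at one site are at distance between $2t_-$ and $2t_+$, while different sites are at distance at least $g_-\gg t_+$. Therefore the isometry class of $m_3$ determines the word up to reversal.

Given $N$, take $n=J+M+1$ with $M$ large. Among the sites $J<s<2n-J$ there are at least $M$ of each parity. Double $p=\lfloor M/2\rfloor$ of the even ones and $q=p+1-N$ of the odd ones. The resulting solution has Skyrmion number $1+p-q=N$. This gives at least
\[
 \frac12\binom Mp\binom Mq\ge\frac{c\,4^M}M
\]
geometrically distinct solutions. Each has $3M+O(J+|N|)$ bubbles. Since $12\pi<38$, each has energy at most $38M$ once $k_0$ is small and $M$ is large. Take $M=\lfloor E/38\rfloor$, and note that $(\log4)/38>1/30$.
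\end{proof}

\section{Appendices}\label{appendices}

\subsection{The equation in stereographic coordinates}\label{stereo}

We verify \eqref{R}. For $m=S(w)$ and $W\in\R^3$,
\[
 P_mW=dS_w\Big(\la^{-1}\big[W_2+iW_1-w\,(W_3+W\cdot m)\big]\Big).
\]
This gives $P_m\hat k=dS_w(-w)$. For $W=\nabla\times m$, one has
\[
 W_2+iW_1=-2\p_z\la=\la^2(\bar ww_z+w\,\overline{w_\bz}),\qquad W_3+W\cdot m=2\la^2\Re w_\bz .
\]
Hence $P_m(\nabla\times m)=dS_w\big(\la(\bar ww_z-ww_\bz)\big)$. Finally, $P_m\Delta m=4\,dS_w(w_{z\bz}-\la\bar ww_zw_\bz)$ is the usual formula for the tension field.

\subsection{Estimates for the approximate solution}\label{approx}

\begin{proof}[Proof of Lemma~\ref{ansatzlem}]
The separation in \eqref{admissible} and the decay of the Bessel functions give the first bound in \eqref{outside}. They also show that $H_i$ and its derivatives of any fixed order are $\tO(k)$ on $D_i$. Since $\Delta w_0=w_0$ away from the centres,
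\begin{equation}\label{resid}
 |\E'(m_0)|\lec\la^2\big(|w_0||\p_zw_0||\p_\bz w_0|+k|w_0||\nabla w_0|+|w_0|^3\big).
\end{equation}
This gives the second bound in \eqref{outside}.

Now take $y_i=0$ and $i\in I_+$. The case $i\in I_-$ is the same with $z$ and $\bz$ exchanged. On $D_i$,
\begin{equation}\label{Gamma}
\begin{gathered}
 \Gamma_+=\frac1z+O(r|\log r|),\qquad \p_z\Gamma_+=-\frac1{z^2}+O(1),\\
 \p_\bz\Gamma_+=-\frac12K_0(r)=\frac12\Big(\log\frac r2+\gamma\Big)+O(r^2|\log r|).
\end{gathered}
\end{equation}
With $w_*=c_i/z$, it follows that $|w_0-w_*|\lel k$ and $|\nabla(w_0-w_*)|\lel k|\log r|$. The function $\log\la$ is Lipschitz, so
\begin{equation}\label{lambda}
 \la(w_0)=(1+\tO(k))\la_*,\qquad \la_*:=\la(w_*)=\frac{2r^2}{r^2+\rho_i^2}.
\end{equation}
Since $|d^2S|\lec\la$ and $\la_*|\log r|\lel1$, the first three bounds in \eqref{inside} follow. By \eqref{resid},
\[
 |\E'(m_0)|\lel\frac{r^4}{(r+k)^4}\,\frac{k^3|\log r|}{r^3}\lel\frac{k^3}{(r+k)^3}.
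\]

Finally, the series for $K_1$ shows that near $0$, $1/w_0$ is $C^2$ and equals $z/c_i+O(r^2)$. So $m_0$ is $C^2$. The centres are the only preimages of $-\hat k$, and $m_0$ has the same orientation as $\Phi_i$ at $y_i$. This gives $N(m_0)$.
\end{proof}

\subsection{Coercivity}\label{coercivity}

We first recall the nondegeneracy of a bubble; compare \cite{BMS,DPW}. Given $\eta\in H^1(\S^2;\R^3)$, write $\eta=\eta_T+f\,x$ with $\eta_T$ tangent to the sphere. Then
\[
 \int_{\S^2}\big(|\nabla\eta|^2-2|\eta|^2\big)=\langle(\Delta_H-2)\eta_T,\eta_T\rangle
 +\int_{\S^2}\big(|\nabla f|^2+4f\operatorname{div}\eta_T\big).
\]
The Hodge Laplacian $\Delta_H$ has eigenvalues $j(j+1)$, $j\ge1$. Its first eigenspace $\mathcal J$ consists of the conformal vector fields, and has dimension six. So, if $Z$ is the projection of $\eta_T$ onto $\mathcal J$,
\begin{equation}\label{sphere}
 \int_{\S^2}\big(|\nabla\eta|^2-2|\eta|^2\big)\ge c\|\eta-Z\|_*^2-C\|f\|_{L^2(\S^2)}\|\eta\|_*,
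\end{equation}
where $\|\cdot\|_*$ is the norm of $H^1(\S^2)$.

We transfer this to $\R^2$ by the conformal map $\Phi_i$. Then $\|\eta\|_*^2=\int(|\nabla\eta|^2+4\om_i|\eta|^2)$, and the left side of \eqref{sphere} becomes $\int(|\nabla\eta|^2-8\om_i|\eta|^2)$. The elements of $\mathcal J$ which vanish at infinity are exactly the combinations of the $Z_{ip}$. Hence, for $Z\in\mathcal J$,
\begin{equation}\label{kernel}
 \|Z\|_*\lec|Z(\infty)|+\sum_p\Big|\int\om_iZ\cdot Z_{ip}\Big|,\qquad
 |Z-Z(\infty)|+r|\nabla Z|\lec\frac{\rho_i}r\|Z\|_* .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{coercive}]
Write $\|\xi\|_i=\|\xi\|_{H^1(D_i)}$. By \eqref{Q}, it suffices to show for each $i$ that
\begin{equation}\label{local}
 \|\xi\|_i^2\lel\|\xi\|_i^2-\int_{D_i}8\om_i|\xi|^2+\sum_p\tau_{ip}(\xi)^2 .
\end{equation}
Let $\Omega=\{k^{1/4}<r<\sigma\}$. By averaging with respect to $dr/r$, choose $R\in(k^{1/4},k^{1/8})$ with
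\[
 R\int_{r=R}|\nabla\xi|^2\lec\frac1\La\int_\Omega|\nabla\xi|^2 .
\]
Let $\eta=\xi$ for $r\le R$, and let $\eta$ be the bounded harmonic extension for $r>R$. Then
\[
 \int_{r>R}|\nabla\eta|^2\lec\frac1\La\int_\Omega|\nabla\xi|^2,\qquad \sup_{r\ge R}|\eta|+\|\eta\|_*\lel\|\xi\|_i .
\]
For $r<R$ we have $|\eta\cdot\Phi_i|\lel k|\xi|$, while $\int_{r>R}\om_i\lel k^{3/2}$. So $f=\eta\cdot\Phi_i$ satisfies $\|f\|_{L^2(\S^2)}\lel k^{3/4}\|\xi\|_i$. Also $\om_i\lel k$ on $\Omega$. Thus \eqref{sphere} yields
\[
 \int_{D_i}\big(|\nabla\xi|^2-8\om_i|\xi|^2\big)\ge c\|\eta-Z\|_*^2+\int_{R<r<\sigma}|\nabla\xi|^2
 -\frac C\La\int_\Omega|\nabla\xi|^2-\tO(k^{3/4})\|\xi\|_i^2 .
\]
By \eqref{kernel},
\[
 \int_{k^{1/4}<r<R}|\nabla\xi|^2\le2\|\eta-Z\|_*^2+\tO(k^{3/2})\|\xi\|_i^2 .
\]
So the term with $C/\La$ can be absorbed. The right side of \eqref{local} is therefore at least $c\,\Sigma^2-\tO(k^{3/4})\|\xi\|_i^2$, where
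\[
 \Sigma:=\|\eta-Z\|_*+\|\nabla\xi\|_{L^2(\Omega)}+\|\xi\|_{L^2(D_i)}+\sum_p|\tau_{ip}(\xi)| .
\]

It remains to show that $\|\xi\|_i\lel\Sigma$. By radial integration, the means of $\xi$ and of $\eta-Z$ over the circle $r=k^{1/4}$ are both $\tO(\Sigma)$. On this circle $\eta=\xi$, so \eqref{kernel} gives
\[
 |Z(\infty)|\lel\Sigma+k^{3/4}\|\xi\|_i .
\]
Moreover
\[
 \int\om_iZ\cdot Z_{ip}=\tau_{ip}(\xi)+O(\|\eta-Z\|_*)+\tO(k^{3/2})\|\xi\|_i .
\]
Hence $\|Z\|_*\lel\Sigma+k^{3/4}\|\xi\|_i$. Since $\|\xi\|_i\lec\Sigma+\|Z\|_*$, the claim follows.
\end{proof}

\subsection{Computation of the amplitude equation}\label{amplitude}

We prove \eqref{amp}. Take $y_i=0$, drop the index $i$ from $c,\rho,\om,\Phi,H$, and let $p\in\{3,4\}$. Since $Y_{ip}$ is tangent,
\[
 \int\E'(m)\cdot Y_{ip}=\int\E'(m_0)\cdot\chi_iZ_{ip}+Q(\xi,Y_{ip})+\int\cN(\xi)\cdot Y_{ip}.
\]
The last term is $\tO(k^4)$, by \eqref{nonlinear}.

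For the middle term, \eqref{inside} gives $\|Y_{ip}-\chi_iZ_{ip}\|_{H^1}+\|Y_{ip}\|_{L^2}\lel k$. The Jacobi equation is
\[
 -\Delta Z_{ip}-8\om Z_{ip}=2(\nabla\Phi\cdot\nabla Z_{ip})\,\Phi .
\]
Its right side is $O(\om)\Phi$, and $|\xi\cdot\Phi|\lel k|\xi|$. The terms in which a derivative falls on $\chi_i$ are $\tO(k)$. By \eqref{Q} and \eqref{hardy}, $|Q(\xi,Y_{ip})|\lel k\|\xi\|_{H^1(D_i)}\lel k^3$.

Let $i\in I_+$, so that $Z_{i3}=dS_{w_*}(\rho/z)$ and $Z_{i4}=dS_{w_*}(i\rho/z)$. Since $|dS_{w_0}-dS_{w_*}|\lel k\la_*$, we obtain
\begin{equation}\label{aint}
 8\pi\rho_0a_i=-4\int\chi_i\,\la_*^2\,\frac{\cR(w_0)}{\bz}\,dx+\tO(k^2).
\end{equation}
On $D_i$, \eqref{Gamma} gives $w_0=w_*(1+\tO(r))$ and $\p_zw_0=-cz^{-2}(1+\tO(r))$, as well as
\[
 \p_\bz w_0=\frac c2\Big(\log\frac r2+\gamma\Big)+H_\bz(0)+\tO(kr).
\]
Put $U_*=\la_*|w_*|^2$. Substituting these expansions and \eqref{lambda} in \eqref{R}, we find
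\[
 \cR(w_0)=\frac{U_*}z\Big[\frac c2\Big(\log\frac r2+\gamma\Big)+H_\bz(0)+\frac k4+\frac{\al c}4\Big]+\cR_1,
 \qquad \la_*|\cR_1|\lel\frac{k^3}{(r+k)^2}.
\]
As $\la_*/r\lel1/(r+k)$, the remainder contributes $\tO(k^2)$ to \eqref{aint}. Removing $\chi_i$ from the main term costs $\tO(k^3)$.

The substitution $u=r^2/\rho^2$ gives
\[
 \int_{\R^2}\frac{\la_*^2U_*}{r^2}\,dx=8\pi\int_0^\infty\frac{u\,du}{(1+u)^3}=4\pi,\qquad
 \int_{\R^2}\frac{\la_*^2U_*}{r^2}\log\frac r\rho\,dx=4\pi\int_0^\infty\frac{u\log u\,du}{(1+u)^3}=2\pi .
\]
Therefore
\[
 \rho_0a_i=c\Big(\log\frac2\rho-\gamma-\frac{1+\al}2\Big)-\frac k2-2H_\bz(0)+\tO(k^2).
\]
By \eqref{rho0} and \eqref{fH}, this is \eqref{amp}.

For $i\in I_-$, we have $w_*=c/\bz$, and \eqref{aint} holds with $z$ in place of $\bz$. With the same bound on the remainder,
\[
 \cR(w_0)=\frac{U_*}\bz\Big[\frac c2\Big(\log\frac r2+\gamma\Big)+H_z(0)+\frac{\al c}4\Big]
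 -\frac{k\la_*c^2}{4\bz^3}+\cR_1 .
\]
The chiral term now integrates to zero, because $1/(z\bz^3)$ has zero mean on circles. The other terms are evaluated as before, and \eqref{amp} follows. \hfill$\Box$

\end{document}
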